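\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Forests, Tutte polynomials and graph convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Lyons, the local statistics of a large sparse graph determine its number of spanning trees up to a subexponential factor. We prove the same for the number of forests, for the number of connected spanning subgraphs, and for the Tutte polynomial in the whole region $x,y\ge1$, $(x-1)(y-1)\le1$. This is the region of the random-cluster model with $q\le1$. The corresponding random subgraphs converge along every locally convergent graph sequence with uniformly integrable degrees. On $\Z^d$ we obtain that the arboreal gas and the random-cluster model with $q<1$ have an infinite-volume limit along tori for all values of the parameters, and that this limit is their only translation-invariant infinite-volume measure. The method also applies to generic rigidity matroids and to the minimum driver node sets of a directed network. It resembles the local improvement scheme known for maximum matchings, with relative entropy in the role of the number of unmatched vertices.
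\end{abstract}

\section{Introduction and results}

Beringer and Tim\'ar \cite{BT} proved that the expected matching ratio converges along locally convergent sequences of random directed graphs. By the work of Liu, Slotine and Barab\'asi \cite{LSB}, this determines the asymptotic proportion of nodes needed to control the network. Their argument builds on that of Elek and Lippner \cite{EL}; see also \cite{NO}. Independent labels are used to improve a matching by local steps, and after a bounded amount of improvement the deficit is small on \emph{every} graph. The outcome is essentially a function of bounded neighborhoods, so it passes to the limit.

The size of a maximum matching is the rank of a matroid. In this paper we also use local rules, for the problem of \emph{counting} and \emph{sampling} the bases, the independent sets and the spanning sets of matroids defined by sparse graphs. For a matroid $M$ with ground set $E$ and rank function $r$, the Tutte polynomial is
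\begin{equation}\label{eq.tutte}
T_M(x,y)=\sum_{A\subseteq E}(x-1)^{r(E)-r(A)}(y-1)^{|A|-r(A)},
\end{equation}
where $0^0=1$. For $x,y\ge1$ let $\mu_M^{x,y}$ be the probability measure on the subsets of $E$ that is proportional to the terms of this sum. We work in the region
\[
\RR:=\{(x,y): x\ge1,\ y\ge1,\ (x-1)(y-1)\le1\}.
\]
For the cycle matroid of a connected graph, the points $(1,1)$, $(2,1)$ and $(1,2)$ give the uniform spanning tree, the uniform forest and the uniform connected spanning subgraph. The points $(1+1/\beta,1)$ give the \emph{arboreal gas}, in which a forest $A$ has weight $\beta^{|A|}$. The points with $x,y>1$ give the \emph{random-cluster model} with edge parameter $p=1-1/y$ and cluster weight $q=(x-1)(y-1)\le1$.

Our first theorem says that both the polynomial and the measure are continuous under local convergence. The three kinds of matroids in it are defined in Subsection \ref{ss.matroids}.

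\begin{thm}[Convergence of the Tutte polynomial and of its measure]\label{thm.main}
Let $(x,y)\in\RR$, and let $G_n$ be deterministic or random finite graphs that converge to $(G,o)$ in the local weak sense. Assume one of the following.
\begin{itemize}
\item The degree of a uniform vertex of $G_n$ is uniformly integrable, and $M_n$ is the cycle matroid of $G_n$ or its generic rigidity matroid in a fixed dimension.
\item The graphs are directed, and $M_n$ is the head matroid of $G_n$.
\end{itemize}

1) The sequence $\ex\big(|V(G_n)|^{-1}\log T_{M_n}(x,y)\big)$ converges.

2) If $A_n$ has law $\mu_{M_n}^{x,y}$ given $G_n$, then $(G_n,A_n)$ converges in the local weak sense.

\noindent Both limits depend on the sequence only through the law of $(G,o)$.
\end{thm}

For spanning trees, part 1) is due to Lyons \cite{Ly}, whose proof uses the matrix-tree theorem. No such formula is available at the other points with $q<1$. Bencs and Csikv\'ari \cite{BC} found the limit for regular graphs of large girth when $x\ge1$ and $0\le y\le1$, which includes the number of forests. For the same graphs, Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} treated $q\ge2$. On $\Z^d$ the free energy exists for every $q>0$ by amenability \cite{Gr}. To our knowledge, convergence along arbitrary bounded degree convergent sequences was open already for the number of forests.

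The convergence of the measures is a long-standing question even on $\Z^d$. For $q\ge1$ the infinite-volume random-cluster measures are built by monotonicity, and the FKG inequality behind this fails for $q<1$; see \cite{Gr}. The negative correlation inequalities conjectured for forests in \cite{Ka,GW} were proposed as a substitute. Uniqueness for $q<1$ has been proved in ranges of $p$ where a comparison with percolation is effective \cite{Gr,BFO}, and the arboreal gas has been studied through subsequential limits \cite{BCH,HH}. Our second theorem holds for all parameters. The \emph{infinite-volume measures} in it are defined in Subsection \ref{ss.models}. They include all weak limits of finite-volume measures, with arbitrary boundary conditions.

\begin{thm}[The infinite-volume limit on $\Z^d$]\label{thm.lattice}
Let $d\ge2$ and $(x,y)\in\RR$.

1) The measures $\mu^{x,y}$ of the cycle matroids of the tori $(\Z/n\Z)^d$ converge weakly to a measure $\mu_\infty$ on the edge sets of $\Z^d$.

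2) The measure $\mu_\infty$ is the only translation-invariant infinite-volume measure with parameters $(x,y)$.

3) The measure $\mu_\infty$ is a factor of IID for the action of $\Z^d$.
\end{thm}

We do not exclude infinite-volume measures that are not translation-invariant, and we do not prove convergence along boxes at a fixed location.

Both theorems are deduced from a statement about finite matrices. Here $M(V)$ is the matroid of the columns of $V$ over $\R$, and $W_1$ is the transportation distance for the Hamming metric. Local rules are defined in Definition \ref{def.rule}.

\begin{thm}[Approximation by a local rule]\label{thm.rule}
For every $(x,y)\in\RR$, $D\ge1$ and $\eps>0$ there is a local rule with the following property. Let $V$ be an integer matrix with $m$ columns, with entries of absolute value at most $D$, and with at most $D$ non-zero entries in each row and each column. Then the law $\nu$ of the set of columns selected by the rule satisfies
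\[
W_1\big(\nu,\mu_{M(V)}^{x,y}\big)\le\eps m.
\]
\end{thm}

Markov chains for these measures are known to mix rapidly, by the work of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} and of Cryan, Guo and Mousa \cite{CGM} on log-concave polynomials; see also Br\"and\'en and Huh \cite{BH}. These chains are not local, because each step asks whether an element is spanned by the current set. Truncating this question at a finite distance destroys the matroid structure on which the mixing bounds rest.

We get around this by replacing the weight $q^{-r(A)}$ with
\[
\det(I+KV_A^{\mathsf T}V_A)^{\theta},\qquad \theta=\frac{\log(1/q)}{\log K},
\]
where $V_A$ consists of the columns in $A$ and $K$ is a large constant. The new weight has three properties. It agrees with the old one up to a factor $e^{O(\theta m)}$, by the integrality argument of L\"uck \cite{Lu}. It is still log-concave, as was observed for fractional powers of determinants in \cite{ALOV}. Finally, its ratios are given by resolvent entries, so they are uniformly close to local functions. A local dynamics can then reduce the relative entropy to $\eps m$ in bounded time. This is analogous to the removal of short augmenting paths in \cite{EL,BT}.

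Section \ref{s.conc} contains the entropy and concentration inequalities. They are versions of known results, proved here in the form that we need. Theorem \ref{thm.rule} is proved in Subsection \ref{ss.rule}, Theorem \ref{thm.main} in Subsection \ref{ss.mean}, and Theorem \ref{thm.lattice} in Subsection \ref{ss.lattice}.

We close with the consequences for controllability. Following \cite{LSB}, a \emph{minimum driver set} of a directed graph is the complement of the set of heads of a maximum directed matching. The size of these sets is the subject of \cite{BT}, and random choices among them were studied numerically in \cite{JB}. Let $N(G)$ be their number.

\begin{thm}[Convergence of the number of minimum driver sets]\label{thm.driver}
1) If $G_n$ are random finite directed graphs that converge in the local weak sense, then $\ex\big(|V(G_n)|^{-1}\log N(G_n)\big)$ converges. The graphs marked with a uniformly chosen minimum driver set also converge in the local weak sense.

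2) For the directed preferential attachment graphs, $n^{-1}\log N(G_n)$ converges almost surely to a constant.
\end{thm}

\subsection{Notations}

Graphs may have loops and multiple edges. The degree in a directed graph is the total degree. We write $A+e$ and $A-e$ for $A\cup\{e\}$ and $A\setminus\{e\}$. If $Q$ is a square matrix indexed by $E$, then $Q_A$ is its principal submatrix on $A$, and $\det Q_\emptyset=1$.

A function $F$ on the subsets of $E$ is \emph{$c$-Lipschitz} if $|F(A+e)-F(A)|\le c$ for all $A$ and $e$. For probability measures on the subsets of $E$ put
\[
W_1(\nu,\pi):=\sup_{F\ 1\text{-Lipschitz}}(\ex_\nu F-\ex_\pi F),\qquad
H(\nu|\pi):=\sum_A\nu(A)\log\frac{\nu(A)}{\pi(A)}.
\]
By duality, $W_1$ is the minimum of $\ex|A\bigtriangleup A'|$ over all couplings. We use the inequality $\ex_\nu F\le H(\nu|\pi)+\log\ex_\pi e^F$, valid for every $F$. For $a,b>0$ let
\[
\varphi(a,b):=a\log(a/b)-a+b.
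\]
This function is non-negative and homogeneous of degree one. We omit $x,y$ from the notation when they are fixed.

\subsection{Matroids of graphs and graph convergence}\label{ss.matroids}

\begin{defi}[Rigidity matroids and the cycle matroid]\label{def.rigidity}
Fix $\kappa\ge1$ and assign to each vertex $u$ a vector $t_u$ of $\kappa$ indeterminates. The rigidity matrix has $\kappa$ rows for each vertex and one column for each edge. The column of $uv$ contains $t_u-t_v$ in the rows of $u$, $t_v-t_u$ in the rows of $v$, and zeros elsewhere. Its column matroid is the \emph{generic rigidity matroid} in dimension $\kappa$. For $\kappa=1$ this is the \emph{cycle matroid}, whose independent sets are the forests.
\end{defi}

\begin{defi}[Head matroid]\label{def.head}
A \emph{directed matching} is a set of edges with distinct tails and distinct heads. The \emph{head matroid} of a directed graph has the vertices as its ground set. The rank of $A$ is the maximum size of a directed matching with all heads in $A$.
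\end{defi}

The head matroid is the transversal matroid of the bipartite representation used in \cite{BT}. Assign an indeterminate $t_e$ to each edge, and let the $(u,v)$ entry of a matrix be the sum of $t_e$ over the edges from $u$ to $v$. The expansion of the determinant shows that the head matroid is the column matroid of this matrix. Its bases are the complements of the minimum driver sets, so $N(G)=T_M(1,1)$.

All these matroids are representable over $\R$, since algebraically independent real numbers can be substituted for the indeterminates.

\begin{defi}[Local weak convergence \cite{BS}]
Random finite graphs $G_n$ \emph{converge in the local weak sense} to a random locally finite rooted graph $(G,o)$ if, for every $R$, the isomorphism type of the $R$-ball around a uniform vertex of $G_n$ converges in law to that of the $R$-ball around $o$. Isomorphisms must preserve the directions and the marked subsets, if there are any.
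\end{defi}

\begin{defi}[Local rule]\label{def.rule}
Give the vertices and edges of a graph independent uniform labels from $[0,1]$. A \emph{local rule} selects a set of vertices or of edges. For some fixed $R$, the decision about an element must be a measurable function of the isomorphism type of the labeled $R$-ball around it.

For a matrix $V$, the rule is applied to the following marked graph. Put $Q=V^{\mathsf T}V$. The vertices are the columns of $V$, two columns $e\ne f$ are adjacent if $Q_{ef}\neq0$, and the vertices and edges are marked by the corresponding entries of $Q$.
\end{defi}

Thus a local rule is a factor of IID with bounded range. As usual, one label can encode countably many independent random variables.

\subsection{The lattice and network models}\label{ss.models}

\noindent\textbf{Infinite-volume measures.}
Let $\Lambda$ be the graph induced by a box of $\Z^d$. Given a partition $\xi$ of its boundary vertices, let $\Lambda/\xi$ be the graph in which the vertices of each class are identified. We call a probability measure on the edge sets of $\Z^d$ an \emph{infinite-volume measure} with parameters $(x,y)$ if, for every box $\Lambda$, its marginal on the edges of $\Lambda$ is a convex combination of the measures $\mu^{x,y}_{\Lambda/\xi}$ of the cycle matroids of the graphs $\Lambda/\xi$.

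Suppose that $\Lambda$ lies in the bulk of a larger box or torus, and condition on the configuration $B$ outside $\Lambda$. Let $\xi$ describe the connections made by $B$ and by the boundary condition. Then $r(A\cup B)=r(B)+r_{\Lambda/\xi}(A)$ for the edge sets $A$ of $\Lambda$, so the conditional law inside $\Lambda$ is $\mu_{\Lambda/\xi}$. The convex hull of finitely many measures is closed. Hence every weak limit of finite-volume measures is an infinite-volume measure. The DLR random-cluster measures of \cite{Gr} belong to this class by their definition.

\medskip
\noindent\textbf{Preferential attachment graphs.}
We use the model of \cite{BBCS,BT}, with parameters $\ell\ge1$ and $\alpha\in[0,1)$. Each new vertex sends $\ell$ directed edges to earlier vertices. Their heads are chosen independently, uniformly with probability $\alpha$ and proportionally to the degree otherwise. These directed graphs converge in the local weak sense; see \cite{BBCS} and \cite[Section 1.3]{BT}.

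\section{Concentration for log-concave weights}\label{s.conc}

In this section $E$ is a set of size $m$ and $\om$ is a positive function on its subsets. Let $\pi$ be the probability measure proportional to $\om$, and put
\[
b_e(A):=\frac{\om(A+e)}{\om(A)}\qquad(e\notin A).
\]

\begin{defi}[Admissible weight]
The weight $\om$ is \emph{admissible} if for every $A\subseteq E$ the following matrix $X(A)$, indexed by $E\setminus A$, is positive semidefinite:
\[
X_{ee}(A):=1,\qquad X_{ef}(A):=1-\frac{\om(A+e+f)\,\om(A)}{\om(A+e)\,\om(A+f)}\quad(e\ne f).
\]
\end{defi}

If $\om$ is admissible, $S\subseteq E$ and $z_e>0$, then the weight
\begin{equation}\label{eq.tilt}
B\mapsto\om(S\cup B)\prod_{e\in B}z_e\qquad(B\subseteq E\setminus S)
\end{equation}
is admissible too, because the factors $z_e$ cancel in $X$.

\begin{thm}[Entropy and concentration inequalities]\label{thm.entropy}
Let $\om$ be admissible.

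1) If $\nu$ is a strictly positive probability measure and $\beta_e(A):=\nu(A+e)/\nu(A)$, then
\begin{equation}\label{eq.lsi}
H(\nu|\pi)\le\ex_\nu\sum_{e\notin A}\varphi\big(\beta_e(A),b_e(A)\big).
\end{equation}

2) If $F$ is $1$-Lipschitz and $0\le s\le1$, then
\begin{equation}\label{eq.mgf}
\ex_\pi e^{s(F-\ex_\pi F)}\le e^{ms^2}.
\end{equation}
Consequently, every probability measure $\nu$ satisfies
\begin{equation}\label{eq.transport}
W_1(\nu,\pi)\le2\sqrt{mH(\nu|\pi)}.
\end{equation}
\end{thm}

For homogeneous strongly log-concave measures, such inequalities are due to Cryan, Guo and Mousa \cite{CGM}. The proof below combines the Bochner-type identity of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}, the entropic independence of \cite{AJKPV}, and a thinning process as in \cite{CE}. We begin with two lemmas.

\begin{lemma}\label{lem.var}
If $\om$ is admissible, then for all real numbers $c_e$,
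\[
\Var_\pi\Big(\sum_{e\in A}c_e\Big)\le\sum_{e\in E}c_e^2\,\pi(e\in A).
\]
\end{lemma}

\begin{proof}
All expectations are taken under $\pi$. The definition of $b_e$ gives, for every function $\psi$,
\begin{equation}\label{eq.mecke}
\ex\sum_{e\in A}\psi(e,A-e)=\ex\sum_{e\notin A}b_e(A)\psi(e,A).
\end{equation}
Given a function $F$, write $u_e(A)=F(A+e)-F(A)$ and
\[
LF(A):=\sum_{e\in A}u_e(A-e)-\sum_{e\notin A}b_e(A)u_e(A).
\]
By \eqref{eq.mecke}, every function $F'$ satisfies
\begin{equation}\label{eq.form}
\ex(F'\,LF)=\ex\sum_{e\notin A}b_e(A)u_e(A)\big(F'(A+e)-F'(A)\big).
\end{equation}
So $L$ is self-adjoint and non-negative on $L^2(\pi)$, and its kernel consists of the constants.

For distinct $e,f\notin A$ let $h_{ef}(A)=u_f(A+e)-u_f(A)$ and $b_{ef}(A)=b_e(A)b_f(A+e)$. Both are symmetric in $e$ and $f$. For $e\notin A$ we have
\begin{align*}
LF(A+e)-LF(A)={}&u_e(A)+\sum_{f\in A}h_{ef}(A-f)\\
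&-\sum_{f\notin A+e}b_f(A+e)u_f(A+e)+\sum_{f\notin A}b_f(A)u_f(A).
\end{align*}
Substitute this into \eqref{eq.form} with $F'=LF$, and apply \eqref{eq.mecke} to the sum over $f\in A$. With all indices outside $A$ and all functions evaluated at $A$, we get
\begin{align*}
\ex(LF)^2&=\ex\Big(\sum_eb_eu_e^2+\sum_{e\ne f}b_{ef}(u_e+h_{ef})h_{ef}-\sum_{e\ne f}b_{ef}u_e(u_f+h_{ef})+\sum_{e,f}b_eb_fu_eu_f\Big)\\
&=\ex\Big(\sum_eb_eu_e^2+\sum_{e\ne f}b_{ef}h_{ef}^2+\sum_{e,f}X_{ef}\,b_eu_e\,b_fu_f\Big)\\
&\ge\ex\sum_eb_eu_e^2=\ex(F\,LF).
\end{align*}
Hence all non-zero eigenvalues of $L$ are at least $1$, and so $\Var F\le\ex(F\,LF)$. For $F(A)=\sum_{e\in A}c_e$, the right hand side equals $\sum_ec_e^2\pi(e\in A)$ by \eqref{eq.mecke}.
\end{proof}

\begin{lemma}\label{lem.marginals}
If $\om$ is admissible and $\nu$ is a strictly positive probability measure, then
\[
\sum_{e\in E}\varphi\big(\nu(e\in A),\pi(e\in A)\big)\le H(\nu|\pi).
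\]
\end{lemma}

\begin{proof}
For $z\in(0,\infty)^E$ let $g(z)=\ex_\pi\prod_{e\in A}z_e$, and let $\pi_z$ be the measure proportional to $\om(A)\prod_{e\in A}z_e$. Differentiation gives
\[
z_ez_f\,\partial_e\partial_f\log g(z)=\Cov_{\pi_z}(\mathbf 1_{e\in A},\mathbf 1_{f\in A})-\mathbf 1_{e=f}\,\pi_z(e\in A).
\]
By Lemma \ref{lem.var} for $\pi_z$, this matrix is negative semidefinite. Thus $\log g$ is concave and lies below its tangent plane at $(1,\dots,1)$. It follows that
\[
H(\nu|\pi)\ge\sum_e\nu(e\in A)\log z_e-\log g(z)\ge\sum_e\Big(\nu(e\in A)\log z_e-\pi(e\in A)(z_e-1)\Big).
\]
Now choose $z_e=\nu(e\in A)/\pi(e\in A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.entropy}]
\emph{Part 1).} For $0\le t\le1$ let $A_t$ be obtained from $A$ by keeping each element independently with probability $t$. If $A$ has law $\nu$, then $A_t$ has law
\[
\nu_t(S)=\sum_{A\supseteq S}\nu(A)t^{|S|}(1-t)^{|A\setminus S|}.
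\]
For $t>0$ and $e\notin S$ put $\beta_e^t(S)=\nu_t(S+e)/(t\nu_t(S))$. Define $\pi_t$ and $b_e^t$ from $\pi$ in the same way. The formula for $\nu_t$ shows that
\begin{equation}\label{eq.cond}
(1-t)\beta_e^t(S)=\pr_\nu(e\in A\mid A_t=S)
\end{equation}
and
\[
\frac{d}{dt}\nu_t(S)=\sum_{e\in S}\nu_t(S-e)\beta^t_e(S-e)-\nu_t(S)\sum_{e\notin S}\beta^t_e(S)
=\nu_t(S)\Big(\frac{|S|}t-\sum_{e\notin S}\beta_e^t(S)\Big).
\]
The same identities hold for $\pi$. Summing the last one over $S$ gives $\ex_{\nu_t}|S|/t=\ex_{\nu_t}\sum_{e\notin S}\beta_e^t(S)$. Therefore the function $J(t):=H(\nu_t|\pi_t)$ satisfies, for $0<t\le1$,
\begin{equation}\label{eq.Jprime}
J'(t)=\ex_{\nu_t}\Big(\sum_{e\notin S}\beta^t_e\log\frac{\beta^t_e}{b^t_e}-\frac{|S|}t+\sum_{e\notin S}b^t_e\Big)
=\ex_{\nu_t}\sum_{e\notin S}\varphi(\beta^t_e,b^t_e).
\end{equation}

Let $0<t<1$. Under $\pi$, the law of $A\setminus S$ given $A_t=S$ is proportional to the admissible weight \eqref{eq.tilt} with $z_e=1-t$. Apply Lemma \ref{lem.marginals} to the two conditional laws, and use \eqref{eq.cond}, \eqref{eq.Jprime} and the homogeneity of $\varphi$. This gives
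\[
(1-t)J'(t)\le\sum_S\nu_t(S)\,H\big(\pr_\nu(\,\cdot\mid A_t=S)\,\big|\,\pr_\pi(\,\cdot\mid A_t=S)\big)=J(1)-J(t).
\]
The last equality is the chain rule for the relative entropy of the pair $(A_t,A)$. So $(J(1)-J(t))/(1-t)$ is non-decreasing on $(0,1)$. The function $J$ is continuous and $J(0)=0$, hence the limits at the two endpoints give $J(1)\le J'(1)$. This is \eqref{eq.lsi}.

\medskip
\noindent\emph{Part 2).} We use Herbst's argument. Let $\psi(s)=\log\ex_\pi e^{sF}$, and apply \eqref{eq.lsi} to $\nu=e^{sF-\psi(s)}\pi$. Here $\beta_e=b_ee^{su_e}$ with $|u_e|\le1$, so
\[
\varphi(\beta_e,b_e)=\beta_e(su_e-1+e^{-su_e})\le\beta_es^2.
\]
Since $\ex_\nu\sum_{e\notin A}\beta_e=\ex_\nu|A|\le m$, we obtain $s\psi'(s)-\psi(s)=H(\nu|\pi)\le ms^2$. In other words $(\psi(s)/s)'\le m$, and integration gives \eqref{eq.mgf}.

For any $\nu$ and $0<s\le1$, it follows that $\ex_\nu F-\ex_\pi F\le H(\nu|\pi)/s+ms$. If $0<H(\nu|\pi)\le m$, choose $s=\sqrt{H(\nu|\pi)/m}$. In the remaining cases \eqref{eq.transport} is trivial, as $W_1\le m$.
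\end{proof}

The admissible weights that we use are fractional powers of determinants; compare \cite{ALOV,BH}.

\begin{lemma}\label{lem.det}
If $P$ is a positive definite matrix indexed by $E$, $w>0$ and $0\le\theta\le1$, then $\om(A)=w^{|A|}(\det P_A)^\theta$ is admissible.
\end{lemma}

\begin{proof}
For $\theta=0$ the matrix $X(A)$ is the identity, so let $\theta>0$. Fix $A$ and let $\Sigma$ be the Schur complement of $P_A$ in $P$. It is positive definite, and $\det P_{A\cup S}=\det P_A\det\Sigma_S$ for $S\subseteq E\setminus A$. Put $\rho_{ef}=\Sigma_{ef}/\sqrt{\Sigma_{ee}\Sigma_{ff}}$. For all $e,f\notin A$, including $e=f$,
\[
X_{ef}(A)=1-(1-\rho_{ef}^2)^\theta=\sum_{j\ge1}\frac{\theta(1-\theta)(2-\theta)\cdots(j-1-\theta)}{j!}\,\rho_{ef}^{2j}.
\]
The coefficients are non-negative, and the series converges also when $|\rho_{ef}|=1$. Each matrix $(\rho_{ef}^{2j})_{e,f}$ is positive semidefinite by the Schur product theorem.
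\end{proof}

For a real matrix $V$ with Gram matrix $Q=V^{\mathsf T}V$ and a point $(x,y)\in\RR$ with $x,y>1$, we use the parameters
\begin{equation}\label{eq.param}
w=y-1,\qquad q=(x-1)(y-1),\qquad\theta=\frac{\log(1/q)}{\log K}\quad(K>1/q).
\end{equation}
Then $0\le\theta\le1$, and $\mu_{M(V)}(A)$ is proportional to $w^{|A|}q^{-r(A)}$. Let $\pi_K$ be the probability measure proportional to
\begin{equation}\label{eq.weight}
w^{|A|}\det(I+KQ_A)^\theta.
\end{equation}

\begin{cor}\label{cor.transport}
Let $M$ be representable over $\R$, and let $(x,y)\in\RR$ with $x,y>1$. Then \eqref{eq.mgf} and \eqref{eq.transport} hold with $\pi=\mu_M^{x,y}$.
\end{cor}

\begin{proof}
Let $M=M(V)$. By Lemma \ref{lem.det}, the measure $\pi_K$ satisfies \eqref{eq.mgf}. The matrix $Q_A$ has rank $r(A)$, so $\det(I+KQ_A)^\theta\to q^{-r(A)}$ as $K\to\infty$. Hence $\pi_K\to\mu_M$, and \eqref{eq.mgf} passes to the limit. Inequality \eqref{eq.transport} was derived from \eqref{eq.mgf} alone.
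\end{proof}

\section{Convergence of the Tutte polynomial and of its measure}

We first show that small changes of the parameters or of the rank function have a small effect. This lets us ignore the lines $x=1$ and $y=1$, the vertices of large degree, and the boundary conditions.

\begin{lemma}\label{lem.stable}
Let $(x,y)\in\RR$ and $\eps>0$. Let $M$ and $M'$ be matroids representable over $\R$ on a common ground set of size $m$, and put $\Delta=\max_A|r(A)-r'(A)|$.

1) There is $(x',y')\in\RR$ with $x',y'>1$, depending only on $x,y,\eps$, such that
\[
|\log T_M(x',y')-\log T_M(x,y)|\le\eps m,\qquad W_1\big(\mu_M^{x,y},\mu_M^{x',y'}\big)\le\eps m.
\]

2) There is a constant $C=C(x,y,\eps)$ such that
\[
|\log T_M(x,y)-\log T_{M'}(x,y)|\le\eps m+C\Delta,\qquad W_1\big(\mu_M^{x,y},\mu_{M'}^{x,y}\big)\le\eps m+C\Delta.
\]
\end{lemma}

\begin{proof}
1) Replace each coordinate that equals $1$ by $1+\eta$. For small $\eta$ the new point $(x',y')$ lies in $\RR$. The Tutte polynomial has non-negative coefficients \cite{Cr} and total degree at most $m$, so
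\[
T_M(x,y)\le T_M(x',y')\le(1+\eta)^mT_M(x,y).
\]
The measure $\mu_M^{x,y}$ is $\mu_M^{x',y'}$ conditioned on the event that $A$ is spanning (if $x=1$) and independent (if $y=1$). This event has probability $T_M(x,y)/T_M(x',y')$. The relative entropy is therefore at most $\eta m$, and Corollary \ref{cor.transport} bounds the distance by $2\sqrt\eta\,m$.

2) By part 1) we may assume that $x,y>1$. Put $C_0=2|\log(x-1)|+|\log(y-1)|$. The logarithms of the corresponding terms of \eqref{eq.tutte} for $M$ and $M'$ differ by at most $C_0\Delta$. Hence
\begin{equation}\label{eq.lip}
|\log T_M(x,y)-\log T_{M'}(x,y)|\le C_0\Delta,
\end{equation}
and $H(\mu_M|\mu_{M'})\le2C_0\Delta$. Now use Corollary \ref{cor.transport} and the bound $2\sqrt{mH}\le\eps m+H/\eps$.
\end{proof}

\subsection{Approximation by a local rule}\label{ss.rule}

The rule will run a birth and death process for a bounded time. In this process each element of $A$ is removed at rate $1$, and each $e\notin A$ is added at a rate $\tilde b_e(A)$. If $\tilde b_e=b_e$, then $\pi$ is reversible. The next lemma allows an error in the rates, and shows that this error does not accumulate with time.

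\begin{lemma}\label{lem.dynamics}
Let $\om$ be admissible. Suppose that the positive rates $\tilde b_e$ satisfy $\varphi(\tilde b_e(A),b_e(A))\le\delta$ for all $A$ and $e\notin A$. If the process starts from a strictly positive measure $\nu_0$, then its law $\nu_t$ at time $t$ satisfies
\[
H(\nu_t|\pi)\le e^{-t}H(\nu_0|\pi)+\delta m.
\]
\end{lemma}

\begin{proof}
Write $\beta_e(A)=\nu_t(A+e)/\nu_t(A)$. The net flow of probability from $A$ to $A+e$ is $\nu_t(A)(\tilde b_e-\beta_e)$. Therefore
\begin{align*}
\frac d{dt}H(\nu_t|\pi)&=\ex_{\nu_t}\sum_{e\notin A}(\tilde b_e-\beta_e)\log\frac{\beta_e}{b_e}\\
&=\ex_{\nu_t}\sum_{e\notin A}\Big(\varphi(\tilde b_e,b_e)-\varphi(\beta_e,b_e)-\varphi(\tilde b_e,\beta_e)\Big)
\le\delta m-H(\nu_t|\pi),
\end{align*}
where we used \eqref{eq.lsi}. Integrating this inequality proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rule}]
By Lemma \ref{lem.stable} we may assume that $x,y>1$, and we use the notation \eqref{eq.param}. We have $\|V\|\le D^2$, so the spectrum of every $Q_A$ lies in $[0,B]$ with $B=D^4$. The constants $K$, $\tau$, $\eta$ and $j$ are chosen below in this order. They depend only on $x,y,D$ and $\eps$.

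\medskip
\noindent\emph{Step 1: changing the weight.} Let $\lambda_1,\dots,\lambda_{r(A)}$ be the non-zero eigenvalues of $Q_A$. Up to sign, their product is a non-zero coefficient of the characteristic polynomial of an integer matrix, so it is at least $1$. Hence
\[
0\le\sum_i\log(\lambda_i+1/K)=\log\det(I+KQ_A)-r(A)\log K\le m\log(B+1).
\]
After multiplying by $\theta$, this says that the ratio of \eqref{eq.weight} to $w^{|A|}q^{-r(A)}$ lies between $1$ and $(B+1)^{\theta m}$. So $H(\mu_{M(V)}|\pi_K)\le\theta m\log(B+1)$. By \eqref{eq.transport} we can fix $K$ so large that
\begin{equation}\label{eq.step1}
W_1(\mu_{M(V)},\pi_K)\le\eps m/3.
\end{equation}

\noindent\emph{Step 2: local rates.} By Cramer's rule, the ratios of the weight \eqref{eq.weight} are
\[
b_e(A)=w\,\Big(\big[(I+KQ_{A+e})^{-1}\big]_{ee}\Big)^{-\theta}\le w(1+KB).
\]
Given $0<\eta<1$, choose a polynomial $p$ of degree $k\ge1$ such that $|(1+Kt)p(t)-1|\le\eta$ on $[0,B]$. Put
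\[
\tilde b_e(A):=w\,\Big(\big[p(Q_{A+e})\big]_{ee}\Big)^{-\theta}.
\]
By the spectral theorem, $\tilde b_e/b_e$ lies between $(1+\eta)^{-1}$ and $(1-\eta)^{-1}$. Thus $\varphi(\tilde b_e,b_e)=b_e\varphi(\tilde b_e/b_e,1)$ tends to $0$ as $\eta\to0$, uniformly in $V$, $A$ and $e$. The rate $\tilde b_e(A)$ depends only on the marked $k$-ball around $e$ and on the part of $A$ in this ball.

Start the process with rates $\tilde b_e$ from the uniform measure $\nu_0$. Then
\[
H(\nu_0|\pi_K)\le\max_A\log\frac1{\pi_K(A)}\le m\big(\log2+|\log w|+\log(1+KB)\big).
\]
By Lemma \ref{lem.dynamics} and \eqref{eq.transport}, we can fix a large time $\tau$ and a small $\eta$ such that
\begin{equation}\label{eq.step2}
W_1(\nu_\tau,\pi_K)\le\eps m/3.
\end{equation}

\noindent\emph{Step 3: bounding the range.} Let $\lambda=1+w(1+KB)/(1-\eta)$, which bounds all rates. We construct the process from the labels. Each column gets a fair coin for its initial state and a Poisson clock of rate $\lambda$ with independent uniform marks. When the clock of $e$ rings, the mark is used to remove $e$ with probability $1/\lambda$ if $e\in A$, and to add $e$ with probability $\tilde b_e(A)/\lambda$ if $e\notin A$.

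The local rule decides about $e$ as follows. It runs the same construction, with the same labels, for the submatrix formed by the columns within distance $jk$ of $e$. It selects $e$ if $e$ is present at time $\tau$.

The two processes use the same update function at every column within distance $(j-1)k$ of $e$. At such a column, a disagreement can arise only when its clock rings while some column within distance $k$ already disagrees. Suppose that the processes disagree at $e$ at time $\tau$, and trace the disagreement backwards. We find columns $e=e_0,e_1,\dots,e_{j-1}$, each within distance $k$ of the previous one, whose clocks ring at decreasing times in $[0,\tau]$. A $k$-ball has at most $L:=(D^2+1)^k$ columns, so this has probability at most $(L\lambda\tau)^j/j!$. Fix $j$ such that this is at most $\eps/3$. Then the law $\nu$ of the selected set satisfies $W_1(\nu,\nu_\tau)\le\eps m/3$. Together with \eqref{eq.step1} and \eqref{eq.step2}, this proves the theorem.
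\end{proof}

\subsection{Convergence of the mean and of the measure}\label{ss.mean}

Fix one of the kinds of matroids in Theorem \ref{thm.main}, and write $M(G)$ for the matroid of this kind defined by $G$. In this subsection $n$ is the number of vertices of a graph and $m$ is the size of the ground set. By a \emph{local function} we mean a bounded function $f(G,v)$ that depends only on the isomorphism type of a ball of fixed radius around $v$.

\begin{prop}\label{prop.bounded}
Let $(x,y)\in\RR$, $D\ge1$ and $\eps>0$. There are a local rule and a local function $f$ such that the following hold for every finite graph $G$ with maximum degree at most $D$.

1) The law $\nu_G$ of the selected set satisfies $W_1(\nu_G,\mu_{M(G)})\le\eps n$.

2) $\big|\log T_{M(G)}(x,y)-\sum_vf(G,v)\big|\le\eps n$.
\end{prop}

To apply Theorem \ref{thm.rule}, we replace the indeterminates by bounded random integers. The next lemma is a form of the Schwartz--Zippel argument which controls all subsets at once.

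\begin{lemma}\label{lem.generic}
Let $V(t)$ be a matrix with $m$ columns whose entries are linear in the indeterminates $t_1,\dots,t_k$. Suppose that each $t_i$ occurs in at most $D$ columns. Substitute independent uniform elements of $\{1,\dots,N\}$ for the $t_i$, where $N\ge D$. Then the rank functions $r$ before and $r'$ after the substitution satisfy, for every $a>0$,
\[
\pr\Big(\max_A|r(A)-r'(A)|>Da\Big)\le2^{m+k}(D/N)^a.
\]
\end{lemma}

\begin{proof}
Fix $A$ and substitute the indeterminates one at a time. The rank of $A$ never increases. In one step it decreases by at most $D$, since at most $D$ columns change. Before step $i$, choose a non-zero minor of maximum size. It has degree at most $D$ in $t_i$, so it vanishes identically for at most $D$ values of $t_i$. Hence the conditional probability of a decrease is at most $D/N$. The probability of at least $a$ decreases is then at most $2^k(D/N)^a$. A union bound over $A$ finishes the proof.
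\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.bounded}]
\emph{Part 1).} Consider the matrix with indeterminate entries from Subsection \ref{ss.matroids}. Each indeterminate occurs in at most $D$ columns. Both $m$ and the number of indeterminates are at most $cn$, where $c$ depends only on $D$ and $\kappa$. Use a part of the labels to substitute independent uniform integers from $\{1,\dots,N\}$, and call the resulting matrix $V$.

Given $\delta>0$, apply Lemma \ref{lem.generic} with $a=\delta n/D$. If $N$ is large enough in terms of $c,D,\delta$, then with probability at least $1-\delta$ the rank functions of $M(V)$ and $M(G)$ differ by at most $\delta n$. By Lemma \ref{lem.stable}, a small enough $\delta$ ensures that
\[
\ex\,W_1(\mu_{M(V)},\mu_{M(G)})\le\eps n/2.
\]

The entries of $V$, and the numbers of non-zero entries in its rows and columns, are bounded in terms of $N,D,\kappa$. Apply the rule of Theorem \ref{thm.rule} with accuracy $\eps/(2c)$ to $V$, using an independent part of the labels. Adjacent columns of $V$ correspond to elements at distance at most $2$ in $G$, and the entries of $V^{\mathsf T}V$ are determined locally by the labels. So we have defined a local rule on $G$. The claim follows from the convexity of $W_1$.

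\medskip
\noindent\emph{Part 2).} Call a graph parameter \emph{approximable} if for every $\eps>0$ it is within $\eps n$ of $\sum_vf(G,v)$ for some local function $f$, on all graphs with maximum degree at most $D$. These parameters form a linear space that contains $m$. This space is closed under limits that are uniform after division by $n$.

The expected size of the set selected by a local rule is a sum of local functions. (The probability of an edge is shared between its endpoints.) Since $|A|$ is $1$-Lipschitz, part 1) shows that the mean of $|A|$ under $\mu^{x,y}_{M(G)}$ is approximable, for every $(x,y)\in\RR$.

Fix $0<q\le1$ and put
\[
Z_q(w):=\sum_Aw^{|A|}q^{-r(A)},\qquad h(s):=\frac d{ds}\log Z_q(e^s).
\]
Then $h(s)$ is the mean of $|A|$ at the point $(1+qe^{-s},1+e^s)\in\RR$, so it is approximable. Its derivative is a variance, so $h$ is non-decreasing. Adding an element multiplies the weight of a set by at most $e^s/q$, hence $0\le h(s)\le m\min(1,e^s/q)$. We have
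\[
\log Z_q(w)=\int_{-\infty}^{\log w}h(s)\,ds.
\]
Cutting the integral at $s_0$ and replacing the rest by a Riemann sum of mesh $\eta$ causes an error of at most $m(e^{s_0}/q+\eta)$. Thus $\log Z_q(w)$ is approximable.

Next, $r(A)\le r(E)$ gives
\[
0\le\log Z_{1/2}(w)-m\log w-r(E)\log2\le m\log(1+1/w).
\]
Letting $w\to\infty$ shows that $r(E)$ is approximable. For $x,y>1$ we have $T_{M(G)}(x,y)=(x-1)^{r(E)}Z_q(w)$ with the parameters \eqref{eq.param}, which proves the claim in this case. The remaining points of $\RR$ are covered by part 1) of Lemma \ref{lem.stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
For a finite graph $G$, let $G^D$ be obtained by deleting all edges incident with a vertex of degree larger than $D$. Put
\[
k_D(G):=\sum_v\deg v\cdot\mathbf 1_{\deg v>D}\qquad\text{or}\qquad k_D(G):=2\sum_v\mathbf 1_{\deg v>D},
\]
for the rigidity matroids and for the head matroid, respectively. For the head matroid let $M'=M(G^D)$. Otherwise let $M'$ be $M(G^D)$ with the deleted edges added as matroid loops. In both cases $M'$ and $M(G)$ have the same ground set, and their rank functions differ by at most $k_D(G)$. A matroid loop multiplies the Tutte polynomial by $y$, and it belongs to the random set independently of the other elements.

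Fix $\eps>0$, and apply Proposition \ref{prop.bounded} to $G^D$. Since $G^D$ is determined locally by $G$, Lemma \ref{lem.stable} gives a local function $f$ and a local rule such that every finite graph $G$ satisfies
\begin{equation}\label{eq.general}
\max\Big\{\Big|\log T_{M(G)}-\sum_vf(G,v)\Big|,\ W_1(\nu_G,\mu_{M(G)})\Big\}\le\eps(n+m)+Ck_D(G).
\end{equation}
The constant $C$ depends on $x,y,\eps$ but not on $D$.

Along the sequence $G_n$, the expectation of $m/|V(G_n)|$ is bounded, and
\[
\lim_{D\to\infty}\sup_n\ex\big(k_D(G_n)/|V(G_n)|\big)=0.
\]
For the rigidity matroids this is the uniform integrability. For the head matroid it follows from the tightness of the degree of the root. Let $\delta>0$. Choosing first $\eps$ and then $D$, we can arrange that the right hand side of \eqref{eq.general} for $G_n$, divided by $|V(G_n)|$, has expectation at most $\delta$ for all $n$.

\medskip
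\noindent\emph{Part 1).} By local weak convergence, the expected average of $f(G_n,v)$ tends to $\ex f(G,o)$. So all limit points of the sequence in part 1) are within $\delta$ of $\ex f(G,o)$. As $\delta$ is arbitrary, the sequence converges, and its limit is determined by the law of $(G,o)$.

\medskip
\noindent\emph{Part 2).} Fix a radius $R$, an isomorphism type of marked $R$-balls, and an integer $D'$. Let $F(A)$ be the number of vertices $v$ such that the $R$-ball around $v$, marked with $A$, has this type and contains no vertex whose degree in $G_n$ exceeds $D'$. Any given element lies in at most $(D'+1)^R$ balls that satisfy the degree restriction, so $F$ is $(D'+1)^R$-Lipschitz.

By \eqref{eq.general}, the expectations of $F/|V(G_n)|$ for $A_n$ and for the output of the local rule differ by at most $(D'+1)^R\delta$. The second expectation is the expected average of a local function, so it converges to a limit determined by $(G,o)$. Since $\delta$ is arbitrary, the same holds for the first one. Finally, the probability that the $R$-ball around the root violates the degree restriction tends to $0$ as $D'\to\infty$, uniformly in $n$. Hence the probability of each marked ball converges. The limits sum to $1$, because the unmarked balls converge in law and each of them has finitely many markings.
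\end{proof}

\subsection{The infinite-volume limit on $\Z^d$}\label{ss.lattice}

\begin{proof}[Proof of Theorem \ref{thm.lattice}]
For $\eps>0$ take the local rule of Proposition \ref{prop.bounded} for the cycle matroid, with $D=2d$. Let $\nu^\eps$ be the law of its output on $\Z^d$. Let $\CC$ be an event that depends on $j$ edges. On a large torus or box, let $F(A)$ be the number of translates of $\CC$ that are supported in the graph and occur for $A$. This function is $j$-Lipschitz.

\medskip
\noindent\emph{Part 1).} Let $\mu_n$ be the measure on the torus $(\Z/n\Z)^d$. It is translation-invariant, so $\ex_{\mu_n}F=n^d\mu_n(\CC)$. For large $n$, the mean of $F$ for the output of the rule is $n^d\nu^\eps(\CC)$. Therefore
\[
|\mu_n(\CC)-\nu^\eps(\CC)|\le j\eps
\]
for all large $n$. It follows that $\mu_n(\CC)$ converges. The limit measure $\mu_\infty$ satisfies $\nu^\eps(\CC)\to\mu_\infty(\CC)$ as $\eps\to0$.

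\medskip
\noindent\emph{Part 2).} By Subsection \ref{ss.models}, $\mu_\infty$ is a translation-invariant infinite-volume measure. Let $\mu'$ be another one, and let $\Lambda$ be a cube with $|\Lambda|$ vertices and $|\partial\Lambda|$ boundary vertices. For every $\xi$, the rank functions of $\Lambda$ and $\Lambda/\xi$ differ by at most $|\partial\Lambda|$. Use Lemma \ref{lem.stable}, Proposition \ref{prop.bounded} and the convexity of $W_1$. They show that the marginal of $\mu'$ on $\Lambda$ is within distance
\[
(d+1)\eps|\Lambda|+C|\partial\Lambda|
\]
of the output of the rule on $\Lambda$, where $C$ does not depend on $\Lambda$. Compare the two means of $F$, divide by $|\Lambda|$, and let $\Lambda$ grow. We get $|\mu'(\CC)-\nu^\eps(\CC)|\le j(d+1)\eps$. Letting $\eps\to0$ gives $\mu'(\CC)=\mu_\infty(\CC)$.

\medskip
\noindent\emph{Part 3).} On each torus, take an optimal coupling of $\mu_n$ with the output of the rule, and average it over the translations. A subsequential limit is a translation-invariant coupling of $\mu_\infty$ and $\nu^\eps$ in which each edge disagrees with probability at most $\eps$. So $\nu^\eps\to\mu_\infty$ in Ornstein's $\bar d$-metric. Each $\nu^\eps$ is a factor of IID, and the finite-valued factors of IID on $\Z^d$ form a $\bar d$-closed class \cite{OW}.
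\end{proof}

\subsection{Almost sure convergence for directed networks}\label{ss.as}

Theorem \ref{thm.main} can be applied to each realization of a random sequence that converges almost surely in the local weak sense. For the head matroid, this covers the directed Erd\H{o}s--R\'enyi graphs and configuration models treated in \cite[Section 3.2.1]{BT}. For preferential attachment graphs we use the martingale argument of \cite[Section 3.2.2]{BT}, with \eqref{eq.lip} in place of the bound on the change of the matching number.

\begin{proof}[Proof of Theorem \ref{thm.driver}]
Part 1) is Theorem \ref{thm.main} for the head matroid at $(x,y)=(1,1)$.

For part 2), fix $(x,y)\in\RR$ with $x,y>1$, and put $Y_n=\log T_{M(G_n)}(x,y)$. Consider the Doob martingale of $Y_n$ obtained by revealing, at step $k$, the edges sent by the $k$th vertex. Take two possible outcomes of step $k$ with the same past, and let $J$ be the set of the heads chosen in either of them. Then $|J|\le2\ell$.

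In the two outcomes, the vertices outside $J$ have the same degrees, and the set $J$ has the same total degree. So we can couple the later steps in such a way that each new edge either has the same head in both graphs, or has its head in $J$ in both. This preserves the equality of the degrees outside $J$ and of the total degree of $J$.

The two final graphs differ only in edges with heads in $J$. Hence the rank functions of their head matroids differ by at most $2\ell$. By \eqref{eq.lip}, the martingale differences are at most $2\ell C_0$ in absolute value. The Azuma--Hoeffding inequality and the Borel--Cantelli lemma give $(Y_n-\ex Y_n)/n\to0$ almost surely. With Theorem \ref{thm.main}, it follows that $Y_n/n$ converges almost surely to a constant.

By part 1) of Lemma \ref{lem.stable}, the sequence $n^{-1}\log N(G_n)$ is a uniform limit of countably many such sequences $Y_n/n$. So it also converges almost surely to a constant.
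\end{proof}

\end{document}
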